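# Quantum invariants of graph manifolds: exact asymptotics and the volume conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Murakami and Tran found two terms of the asymptotics of the Witten–Reshetikhin–Turaev invariant at $e^{4\pi i/r}$ for certain integral surgeries on torus knots. We prove an exact Laplace-integral formula, and hence an expansion to all orders, for every closed graph manifold. We deduce the Turaev–Viro volume conjecture for every 3-manifold with empty or toroidal boundary and zero simplicial volume. We also extend the explicit Murakami–Tran formula to all rational homology spheres that are Seifert fibred over $S^2$ with at most three singular fibres. Finally, we show that logarithmic terms occur in general.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$. Fix a positive integer $s$ not divisible by $4$. A *level* is an integer $r\ge3$ coprime to $s$. If $M$ is obtained by surgery on a framed link in $S^3$, put
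$$\tau_{r,s}(M)=\frac{\langle\omega,\dots,\omega\rangle}{U_+^{b_+}U_-^{b_-}},\qquad A=e(s/4r).$$
This is the normalization of [Li, MT]. Here $U_\pm\neq0$ is the bracket of the $\pm1$-framed unknot decorated by $\omega$, and $b_\pm$ count the positive and negative eigenvalues of the linking matrix. The case $s=1$ is Witten's invariant. The case $s=2$ is the invariant $\hat\tau_r(M;e^{4\pi i/r})$ of [MT].

A *graph manifold* means a closed connected oriented 3-manifold with simplicial volume $\|M\|=0$.

### Previous results

**Asymptotics.** Murakami and Tran [MT] treat $s=2$ and integral $p$-surgery on the torus knot $T(a,b)$, with $p>ab$ and $\gcd(p,ab)=1$. They express the terms of orders $r^{3/2}$ and $r$ through Chern–Simons invariants and torsions. They leave open whether these terms vanish, and hence whether the volume conjecture holds for these manifolds. Ohtsuki and Takata [OT] found the leading term for the Seifert manifolds $S(-2,p_1,p_2)$. Putrov and Singh [PS] treat Brieskorn spheres and further examples at other roots of unity.

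For $s=1$, expansions for Seifert manifolds are in [Rz, Ha], and Borel summation for Seifert homology spheres is in [AM, A+]. Y. Murakami [Mu] obtained expansions for negative definite plumbing trees.

**The volume conjecture.** Detcherry and Kalfagianni [DK], extending [CY], conjectured that
$$\limsup_{r\to\infty,\ r\text{ odd}}\frac{2\pi}{r}\log TV_r(M)=v_3\|M\|\tag{1}$$
for every compact orientable $M$ with empty or toroidal boundary. When $\|M\|=0$ they proved the upper bound. In that case equality was known for:

- link complements in $S^3$ [DKY];
- Seifert manifolds with boundary or with an orientation-reversing involution [Ma, DKM];
- certain plumbed manifolds with boundary [DKM], and doubles of known examples.

The recent paper [KMW] reviews this list and adds closed examples that have hyperbolic pieces.

### New results

Let $\mathcal K$ be the space of real-analytic functions $K:(0,\infty)\to\mathbb C$ such that:

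- $K(u)=O(e^{\epsilon u})$ as $u\to\infty$, for every $\epsilon>0$;
- for small $u$, $K(u)$ is a finite sum $\sum_l h_l(\sqrt u)(\log u)^l$ with each $h_l$ holomorphic at $0$.

Put $\mathcal LK(r)=\int_0^\infty e^{-2\pi ru}K(u)\,du$.

**Theorem A.** *Let $M$ be any graph manifold. There are $\kappa\in\frac12\mathbb Z$, $n\in\mathbb Z$, $N\ge1$ and $K_c\in\mathcal K$ such that, at every level $r$,*
$$\tau_{r,s}(M)=r^\kappa\sin^n(\pi s/r)\sum_{c\in N^{-1}\mathbb Z/\mathbb Z}e(cr)\,\mathcal LK_c(r).\tag{2}$$
*Consequently:*

1. *For some $\kappa'\in\frac12\mathbb Z$ and $L\ge 0$ there is a full asymptotic expansion*
$$\tau_{r,s}(M)\sim\sum_c e(cr)\sum_{j\ge0}\sum_{l=0}^L a_{c,j,l}\,r^{\kappa'-j/2}(\log r)^l.$$
2. *On each residue class of levels mod $N$, either $\tau_{r,s}(M)$ vanishes identically, or $\tau_{r,s}(M)\sim Cr^a(\log r)^l$ with $C\ne0$, $a\in\frac12\mathbb Z$ and $l\in\mathbb Z_{\ge0}$.*

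The plumbing may be indefinite or degenerate, and may have cycles and vertices of positive genus. Because (2) holds at every level, it carries non-vanishing from $r=3$ to large $r$. This gives the next theorem.

**Theorem B.** *Conjecture (1) holds for every compact connected orientable $M$ with empty or toroidal boundary and $\|M\|=0$. More precisely, there are an even $N$ and constants $C>0$, $a$, $l$ such that $TV_r(M)\sim Cr^a(\log r)^l$ along $r\equiv3\pmod N$.*

For small Seifert manifolds we identify the leading coefficients. Let $M$ be a rational homology sphere, Seifert fibred over $S^2$ with at most three singular fibres. It is surgery on an $f$-framed unknot and three meridians with coefficients $p_j/q_j$, where $p_j\ge1$. Using the moves $(f,q_j)\mapsto(f\pm1,q_j\pm p_j)$, we arrange that

- every $p_jq_j$ is even;
- either $f=0$, or $f=1$ and all $p_j$ are odd.

Put $E=f-\sum q_j/p_j$. Then $|H_1M|=p_1p_2p_3|E|$ and
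$$\pi_1M=\langle\gamma_1,\gamma_2,\gamma_3,h\mid\gamma_j^{p_j}=h,\ x_1x_2x_3=1\rangle,$$
where $x_1=\gamma_1^{q_1}h^{-f}$, $x_2=\gamma_2^{q_2}$ and $x_3=\gamma_3^{q_3}$.

Let $\mathcal C$ be the closed 1-manifold of tuples $(y,\nu_1,\nu_2,\nu_3)$ with $y\in\mathbb R/\mathbb Z$, $\nu_j\in\mathbb R/p_j\mathbb Z$ and $\nu_j\equiv y\pmod 1$. It has local coordinate $y$. A point records eigenvalues $e(y)$ of $h$ and $e(\nu_j/p_j)$ of $\gamma_j$. Using real lifts, put
$$\Phi=fy^2-\sum_j\frac{q_j\nu_j^2}{p_j},\qquad \vartheta=\frac{\Phi'}2=fy-\sum_j\frac{q_j\nu_j}{p_j},\qquad R=\frac{\prod_j\sin(2\pi\nu_j/p_j)}{\sin2\pi y}.$$

The points with $\vartheta\in\mathbb Z$ are the homomorphisms $\chi:H_1M\to U(1)$. For these put $\operatorname{cs}(\chi)=\Phi-2\vartheta y+f\vartheta$. If $\chi$ is a pole of $R$, then $R(\chi)$ means the constant Laurent coefficient.

Let $X$ be the finite set of $SL_2(\mathbb C)$-characters $\rho$ with $\rho(h)=\pm1$ and no $\rho(\gamma_j)$ central. It contains every irreducible character. For $\rho\in X$ choose lifts with $y\in\{0,\frac12\}$, and put
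$$\operatorname{cs}(\rho)=\Phi,\qquad\mathcal T(\rho)=\prod_j\frac{2|\sin(2\pi\nu_j/p_j)|}{\sqrt{p_j}}.$$

These are known invariants. Modulo $1$, $\operatorname{cs}$ is the Chern–Simons invariant of $\rho$ or of $\chi\oplus\bar\chi$ [KK, Au], with the sign convention of [MT]. For irreducible $\rho$, $\mathcal T(\rho)^{-2}$ is the absolute value of the adjoint torsion [Fr]. For the manifolds of [MT], $\pm4R(\chi)/\sqrt{|H_1M|}$ is their abelian torsion factor. Our proof uses only the explicit formulas.

Call $\rho\in X$ *special* if $\rho(h)=(-1)^{f+1}$ and $\sum_j\operatorname{tr}\rho(x_j)<-2$. Define its multiplicity $m(\rho)$ as follows.

| $\rho$ | special | not special |
|---|---|---|
| irreducible, in $SU(2)$ | $1$ | $1$ |
| irreducible, in $SL_2(\mathbb R)$ | $2$ | $0$ |
| reducible | $3/2$ | $1/2$ |

**Theorem C.** *There are signs $\epsilon_\rho$ independent of $r$, and eighth roots of unity $\omega_r$ depending only on $r$ mod $8$, such that*
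$$\begin{aligned}\omega_r^{-1}\tau_{r,2}(M)={}&\frac{i\,r^{3/2}}{8\pi}\sum_{\rho\in X}\epsilon_\rho\, m(\rho)\mathcal T(\rho)e^{\pi ir\operatorname{cs}(\rho)}\\&+\frac{e(\operatorname{sgn}(E)/8)\,r}{2\pi\sqrt{|H_1M|}}\sum_\chi R(\chi)e^{\pi ir\operatorname{cs}(\chi)}+O(r^{1/2}).\end{aligned}$$

By [Mo], this covers every rational surgery on $T(a,b)$ except the slopes $0$ and $ab$, which Theorem A covers. The table interprets the index sets of [MT] in terms of real forms, which was done there only for $a=2$.

(For comparison with the arXiv text of [MT]: the factor $2$ in its stated $A(n)$ should be the $1/4$ of its derivation. Also, the labels $SU(2)$ and $SU(1,1)$ in its stated criterion are interchanged relative to its proof.)

The logarithms in Theorem A cannot be removed.

**Theorem D.** *Let $M_0$ be the boundary of the plumbing of two trivial disc bundles over tori. For $s=1$ and $s=2$ we have $\tau_{r,s}(M_0)\sim C_s\,r^{10}\log r$ with $C_s>0$. Hence the asymptotic expansion conjecture is false in its usual form without logarithms ([MT, Conjecture 1], [Mu, Conjecture 1.1]).*

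For a general graph manifold we prove that the phases $c$ in (2) are rational, but we do not identify them with Chern–Simons invariants.

## 2. Quadratic sums

A *quadratic sum* is a sequence
$$S(r)=\sum_{x\in\delta+\{0,\dots,r-1\}^d}P(x)\,e\Big(\frac{x^TBx}{2r}+\ell\cdot x\Big),\qquad r\ge1.$$
Here $d\ge0$, $\delta\in[0,1]^d$, $\ell\in\mathbb Q^d$, $P$ is a polynomial, and $B$ is any rational symmetric matrix.

Let $\mathcal Q$ be the linear span of the sequences $r^je(cr+c'/r)S(r)$, with $j\in\mathbb Z$ and $c,c'\in\mathbb Q$. It is an algebra containing all periodic sequences.

Let $\mathcal E$ be the set of finite sums $r^j\sum_ce(cr)\mathcal LK_c(r)$, with $j\in\mathbb Z$, $c\in\mathbb Q$ and $K_c\in\mathcal K$. This section proves that $\mathcal Q\subset\mathcal E$.

**Lemma 1.** *$\mathcal E$ is a vector space containing $1$. It is stable under multiplication by $r^je(cr+c'/r)$.*

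*Proof.* Let $g$ be entire and of subexponential growth on $[0,\infty)$, and let $K\in\mathcal K$. Then the convolution $g*K$ lies in $\mathcal K$. Indeed, the growth bound is clear, and analyticity follows by splitting the integral at a fixed positive point. The form near $0$ follows from
$$(g*K)(u)=u\int_0^1g(u-ux)K(ux)\,dx.$$
Now take $g=2\pi$ and $g=\sum_{n\ge1}\frac{(4\pi^2ic')^nu^{n-1}}{n!\,(n-1)!}$. Their Laplace transforms are $1/r$ and $e(c'/r)-1$. The first choice lets us raise $j$, so that any two elements of $\mathcal E$ can be added. The second gives stability under $e(c'/r)$. ∎

We use the classical method of continuing sublevel-set integrals by a differential system (see [AGV]). The additional point is that our estimates are uniform in the linear part of the phase.

Fix $B$ and an integer $N_0\ge1$ with $N_0B$ integral. For $m\in N_0^{-1}\mathbb Z^d$ put $\phi(y)=\frac12y^TBy+m\cdot y$. For a closed face $F$ of $[0,1]^d$, of any dimension, put
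$$G^m_{F,P}(t)=\int_{F\cap\{\phi\le t\}}P .$$

Given constants $N,L,C$, let $\Lambda=N^{-1}\mathbb Z$ and let $J$ be a component of $\mathbb R\setminus\Lambda$. Put
$$V_J=\{t\in\mathbb C:\operatorname{dist}(\operatorname{Re}t,J)<1/(2N)\},\qquad \Sigma_J=V_J\setminus(\mathbb R\setminus J).$$
A function $G$ on $J$ is *tame of size $a$* if it satisfies the following two conditions.

- **(T1)** It extends holomorphically to $\Sigma_J$, with $|G(t)|\le a(1+|\operatorname{Im}t|)^C$.
- **(T2)** For each endpoint $c$ of $J$, it continues to the universal cover of $0<|t-c|<1/(2N)$. There $|G|\le ae^{C|\theta|}$, where $\theta$ is the angle turned from $J$. Moreover $(\mu^2-1)^LG=0$, where $\mu$ is the monodromy about $c$.

**Lemma 2.** *Given $B,N_0,F,P$, there are $N,L,C,a$ such that $G^m_{F,P}|_J$ is tame of size $a$ for all $m$ and all $J$.*

*Proof.* We omit the superscript $m$. All implied constants are independent of $m$ and $J$.

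*Step 1: a differential system.* Let $Y$ be an affine vector field on $F$ with $Y\phi=\lambda(\phi)$ for some polynomial $\lambda$. For a test function $\psi$, apply the divergence theorem to $\big(\int_\phi^\infty\psi\big)PY$. This gives the identity of distributions
$$\lambda(t)\,G_{F,P}'=G_{F,\operatorname{div}(PY)}-\sum_{F'}G_{F',\,P\,Y\cdot\mathbf n}.\tag{3}$$
Here $F'$ runs over the facets of $F$, and $\mathbf n$ is the outward normal.

Fix $D\ge d+\deg P$. Let $\mathbf G$ be the vector of all $G_{F,y^\alpha}$, over all faces $F$ and all monomials in their free coordinates with $|\alpha|+\dim F\le D$. Its components are bounded by $1$ on $\mathbb R$, and (3) closes on them.

Give $(F,\alpha)$ the weight $|\alpha|+2\dim F$. The right side of (3) never raises the weight. Terms of equal weight come only from the linear part of $Y$.

*Step 2: bounded vector fields.* In the free coordinates of $F$ write
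$$\phi|_F=\tfrac12y^TB_Fy+m_F\cdot y+\phi_F.$$
The entries of $m_F$ lie in $N_0^{-1}\mathbb Z$, and $\phi_F\in(2N_0)^{-1}\mathbb Z$. There are two cases.

(a) Suppose $m_F\notin\operatorname{im}B_F$. Some $v$ in a fixed integral basis of $\ker B_F$ then has $|m_F\cdot v|\ge1/N_0$. The constant field $Y=v/(m_F\cdot v)$ is $O(1)$, and $\lambda=1$.

(b) Suppose $m_F\in\operatorname{im}B_F$. Let $B_F^+$ be the pseudoinverse, which is rational, and put
$$w=B_F^+m_F,\qquad z=y+w,\qquad c_F=\phi_F-\tfrac12m_F\cdot w.$$
Then $\phi=\frac12z^TB_Fz+c_F$ and $|w|=O(|m_F|)$. The numbers $c_F$ and the values of $\phi$ at vertices have bounded denominators. Choose $N$ so that they all lie in $\Lambda$.

The Euler field $z$ has $\lambda(t)=2(t-c_F)$. If $m_F=0$, take $Y=z=y$. Otherwise $z$ may be large, so we correct it by a field that annihilates $\phi$. With $v=m_F/|m_F|^2$, take
$$\begin{aligned}Y&=z-(v^TB_Fz)\,w+(w^TB_Fz)\,v\\&=y-(v^TB_Fy)\,w+(m_F\cdot y)\,v+2(\phi_F-c_F)\,v.\end{aligned}$$
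The first line shows that $Y\phi=2(\phi-c_F)$. The second shows that the linear part of $Y$ is $O(1)$.

Suppose that $\phi(F)$ meets $J$, at a point $t_0$. Since $|m_F|\ge1/N_0$, we have $|\phi_F-t_0|=O(|m_F|)$. For $t\in V_J$ we also have $|t_0-c_F|\le2+|t-c_F|$. Hence the constant part of $Y$ is $O(1+|t-c_F|)$.

If $\phi(F)$ misses $J$, as it does for every vertex, we use the equation $G_{F,P}'=0$ on $J$ in place of (3).

We obtain $\mathbf G'=\mathbf A(t)\mathbf G$ on $J$, where $\mathbf A$ is rational with poles in $\Lambda$. In particular $\mathbf G|_J$ is analytic and continues along every path in $\mathbb C\setminus\Lambda$. Put $\Delta=\operatorname{dist}(t,\Lambda)$. On $V_J$, the entries of $\mathbf A$ between equal weights are $O(1/\Delta)$. The entries that lower the weight are $O(1+1/\Delta)$, and all others vanish.

*Step 3: bounds.* Gronwall's inequality along circles centred at an endpoint of $J$ gives the bound in (T2).

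Any other point of $\Sigma_J$ with $|\operatorname{Im}t|\le1$ is joined to the midpoint of $J$ by a path of bounded length on which $\Delta\ge1/(2N)$. So $\mathbf G=O(1)$ there.

For $u=|\operatorname{Im}t|\ge1$, divide each component of weight $k$ by $u^k$. Along vertical lines the rescaled vector satisfies a system with coefficients $O(1/u)$. Gronwall's inequality gives (T1).

*Step 4: monodromy.* Fix $m$. In case (b), use (3) again, now with $Y=z$ and with the monomials $z^\alpha$ as basis. We have $\operatorname{div}(z^\alpha z)=(|\alpha|+\dim F)z^\alpha$. So the resulting system is triangular, with diagonal entries $0$ or $\frac{|\alpha|+\dim F}{2(t-c_F)}$.

Its monodromy matrices are therefore triangular with diagonal entries $\pm1$. Thus $(\mu^2-1)^L\mathbf G=0$, where $L$ is the length of $\mathbf G$. ∎

**Proposition 3.** $\mathcal Q\subset\mathcal E$.

*Proof.* By Lemma 1 it suffices to treat a quadratic sum $S$. For $0\le\delta\le1$, the Euler–Maclaurin formula reads
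$$\sum_{k=0}^{r-1}g(k+\delta)=\int_0^rg+\sum_{j=1}^3\frac{\mathsf B_j(\delta)}{j!}\big[g^{(j-1)}\big]_0^r-\frac16\int_0^r\widetilde{\mathsf B}_3(\delta-x)g'''(x)\,dx.$$
Here the $\mathsf B_j$ are Bernoulli polynomials. The periodic function $\widetilde{\mathsf B}_3$ has Fourier coefficients $O(|n|^{-3})$.

Apply this formula in each variable, expand each $\widetilde{\mathsf B}_3$ in its Fourier series, and substitute $x=ry$. Then $S$ becomes a finite $\mathbb C[r^{\pm1}]$-linear combination of sequences
$$T(r)=\sum_{m\in\ell+\mathbb Z^d}a_m\int_FP_1(y)\,e\big(r(\tfrac12y^TBy+m\cdot y)\big)\,dy.$$
The face $F$, the polynomial $P_1$ and the $a_m$ do not depend on $r$, and $\sum|a_m|(1+|m|)<\infty$.

Choose integers $R_m=O(1+|m|)$ with $|\phi|<R_m$ on the cube. The $m$-th integral equals $\int_{-R_m}^{R_m}e(rt)\,dG^m_{F,P_1}(t)$. Integrating by parts, and using that $r$ is an integer, we get
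$$T(r)=\text{const}-2\pi ir\int_0^1e(rt)H(t)\,dt,\qquad H(t)=\sum_ma_m\sum_{j=-R_m}^{R_m-1}G^m_{F,P_1}(t+j).$$

Choose $N_0$ so that $N_0\ell$ is also integral. Since $\sum|a_m|R_m<\infty$, Lemma 2 shows that $H$ is tame on each interval $J=(c,c+1/N)\subset[0,1]$ with $c\in\Lambda$. Call its continuation $H_J$.

Let $c_0$ be an endpoint of $J$. By (T2), $H_J$ has unipotent monodromy in the variable $z=\sqrt{t-c_0}$. Hence $H_J=\sum_{l<L}h_l(z)(\log z)^l$ with each $h_l$ single-valued. Each $h_l$ is a finite combination of the functions $\mu^{2j}H_J$, with coefficients polynomial in $\log z$. By (T2) it grows at most like a power of $|\log|z||$, so it is holomorphic at $0$.

Together with (T1), this shows that $K_{J,c_0}(u)=H_J(c_0+iu)$ lies in $\mathcal K$. Cauchy's theorem now gives, for every $r\ge1$,
$$\int_Je(rt)H(t)\,dt=i\,e(cr)\,\mathcal LK_{J,c}(r)-i\,e\big((c+\tfrac1N)r\big)\,\mathcal LK_{J,c+1/N}(r).$$
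So $T\in\mathcal E$. ∎

## 3. Proof of Theorem A

Put $\zeta=-A$, $\{k\}=A^{2k}-A^{-2k}=2i\sin(\pi sk/r)$ and $[k]=\{k\}/\{1\}$. We use two standard formulas.

**The plumbing formula** ([Tu, Ch. X, §9], applied to the theories of [BHMV]). Let $M$ be the boundary of the plumbing on a connected graph $\Gamma$ in which no edge joins a vertex to itself. Let the vertex $v$ have genus $g_v\ge0$, Euler number $f_v$ and valence $d_v$. Put $\beta=b_1(\Gamma)+2\sum g_v$. Then
$$\tau_{r,s}(M)=C_\Gamma\,U_+^{\beta-b_+}U_-^{\beta-b_-}\sum_{1\le k_v\le r-1}\ \prod_v\zeta^{f_v(k_v^2-1)}[k_v]^{2-2g_v-d_v}\prod_{\text{edges }vw}[k_vk_w].\tag{4}$$
Here $b_\pm$ refer to the plumbing matrix, and the signs of the edges affect nothing else.

For odd $s$, $C_\Gamma=1$. For even $s$ the modular theory uses only odd $k_v$. The symmetry $k_v\mapsto r-k_v$ converts that formula to (4), with $C_\Gamma=2^{-\beta}$.

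**Gauss sum reciprocity** ([Je, DT]). Let $\mathsf C$ be a nondegenerate integral symmetric $l\times l$ matrix and let $w\in\mathbb Z^l$. Let $n\ge1$ be such that $n\mathsf C$ has even diagonal. Then
$$\sum_{x\in(\mathbb Z/n)^l}e\Big(\frac{x^T\mathsf Cx+2w\cdot x}{2n}\Big)=\frac{n^{l/2}e(\operatorname{sig}\mathsf C/8)}{\sqrt{|\det\mathsf C|}}\sum_{\mu\in\mathbb Z^l/\mathsf C\mathbb Z^l}e\Big(-\frac{(w+n\mu)^T\mathsf C^{-1}(w+n\mu)}{2n}\Big).\tag{5}$$

Completing the square in $U_+=\sum_{k=1}^{r-1}\zeta^{k^2-1}[k]^2$ and applying (5) gives
$$U_+=\overline{U_-}=\frac{A^{-3}}{\{1\}}\sum_{k\bmod 2r}\zeta^{k^2}=\frac{A^{-3}}{\{1\}}\sqrt{\frac{2r}s}\;e(\tfrac18)\sum_{\mu\bmod s}e\Big(-\frac{r(1+2\mu)^2}{4s}\Big).\tag{6}$$

### Legs

A *leg* is a chain of genus-zero vertices $1,\dots,l$, attached to the rest of $\Gamma$ at vertex $1$ and ending in a leaf at vertex $l$. Let $B$ be its matrix, with diagonal entries $f_i$ and adjacent entries $1$. Assume that its *order* $p=|\det B|$ is nonzero. Then $(B^{-1})_{1l}=\pm1/p$.

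We sum over legs by reciprocity, following [Je, Rz]. Up to fixed powers of $\zeta$ and $\{1\}$, a leg attached to a vertex of colour $k$ contributes
$$\xi(k)=\sum_{1\le x_i\le r-1}\zeta^{\sum f_ix_i^2}\{kx_1\}\{x_1x_2\}\cdots\{x_{l-1}x_l\}\{x_l\}.$$
The summand is even and $2r$-periodic in each $x_i$, and it vanishes when $r\mid x_i$. Extend the sum to $(\mathbb Z/2r)^l$, expand the first $l$ braces, and change signs of the variables. This gives
$$\xi(k)=\sum_\pm\pm\sum_{x\in(\mathbb Z/2r)^l}e\Big(\frac{s(x^TBx+2v_\pm\cdot x)}{4r}+\frac12\sum f_ix_i\Big).\tag{7}$$
Here $v_\pm=k\mathbf u_1\pm\mathbf u_l$, and the $\mathbf u_i$ are the standard basis vectors.

Apply (5) with $n=2r$, $\mathsf C=sB$ and $w=sv_\pm+r(f_i)_i$. With $\mu'=2\mu+(f_i)_i$, the resulting exponents are
$$-\frac s{4r}v_\pm^TB^{-1}v_\pm-\frac12\mu'^TB^{-1}v_\pm-\frac r{4s}\mu'^TB^{-1}\mu'.$$
Thus $r^{-l/2}\xi(k)$ is a fixed finite linear combination of terms
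$$e(cr+c'/r)\;e\Big(-\frac{s(B^{-1})_{11}k^2}{4r}+\ell k\Big)\;e\Big(\pm\frac{sk}{2pr}\Big),\qquad c,c',\ell\in\mathbb Q.\tag{8}$$

### A normal form

**Lemma 4.** *A prime graph manifold is one of the following.*

1. *$S^3$, $S^1\times S^2$ or a lens space.*
2. *The boundary of a nondegenerate star-shaped plumbing of spheres, with three legs of orders at least $2$.*
3. *The boundary of a plumbing as in (4), with a chosen set of legs, in which every vertex $v$ outside those legs satisfies*
$$n_v:=2g_v+d_v-2\ \ge\sum_{\text{legs at }v}1/p.\tag{9}$$

*Proof.* By geometrization, $M$ is Seifert fibred or is cut by incompressible tori into Seifert pieces. Suppose first that $M$ is Seifert fibred over an orbifold of positive Euler characteristic. Then $M$ is $S^1\times S^2$ or spherical, which gives case 1 or 2.

Otherwise every piece has a base with $\chi^{\rm orb}\le0$. Cut Möbius bands out of the non-orientable bases until they become orientable. This does not change $\chi^{\rm orb}$. Refibre the part over each Möbius band over the disc with two cone points of order $2$, which has $\chi^{\rm orb}=0$.

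Now use the usual plumbing description [Ne]. Each piece gives a vertex, and each singular fibre of multiplicity $p$ gives a leg of order $p$. Each gluing torus gives a nonempty chain of bivalent genus-zero vertices. At the vertex of a piece, (9) is the inequality $\chi^{\rm orb}\le0$. On the connecting chains both sides of (9) are zero. ∎

### Reduction to quadratic sums

We claim that there are $\kappa\in\frac12\mathbb Z$ and $n\in\mathbb Z$ such that, as a function of the level,
$$\tau_{r,s}(M)\in r^\kappa\{1\}^n\mathcal Q.\tag{10}$$
Since $\tau_{r,s}$ is multiplicative under connected sum, we may assume that $M$ is prime. By (6), all integer powers of $U_\pm$ have the form (10). So it remains to treat the sum in (4), in the three cases of Lemma 4.

*Case 1.* We have $\tau_{r,s}(S^3)=1$ and $\tau_{r,s}(S^1\times S^2)=-2r/\{1\}^2$. For a lens space the sum reduces to $\xi(1)$, and (8) applies.

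*Case 3.* Sum over the legs using (8), and consider one resulting term. At a remaining vertex $v$ write $x^a=e(ask_v/r)$ for real $a$. The last factors of (8) combine with $\{k_v\}^{-n_v}$ to give
$$\frac{x^{\lambda/2}}{\{k_v\}^{n_v}}=\Big(\frac{x^\delta}{x-1}\Big)^{n_v},\qquad\lambda=\sum_{\text{legs at }v}\pm\frac1p,\qquad\delta=\frac{n_v+\lambda}{2n_v}.$$
If $n_v=0$, there are no legs at $v$ and this factor is $1$. Otherwise (9) ensures that $\delta\in[0,1]$.

Since $x^r=1\ne x$, we have
$$\frac{x^\delta}{x-1}=\frac1r\sum_{j=0}^{r-1}j\;e\Big(\frac{s\,k_v(j+\delta)}r\Big).\tag{11}$$
Substitute (11) for each factor. The amplitude is now polynomial. The phase is $1/r$ times a rational quadratic form in the variables $k_v$ and $j+\delta$, plus a rational linear form in the $k_v$.

Finally, write each sum over $1\le k_v\le r-1$ as the sum over $0\le k_v\le r-1$ minus the term $k_v=0$. All the resulting sums are quadratic sums.

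*Case 2.* The same computation applies with one vertex and $n_v=1$, except that now $\delta\in[-\frac14,\frac54]$. The identity $\frac{x^{\delta+1}}{x-1}-\frac{x^\delta}{x-1}=x^\delta$ moves $\delta$ into $[0,1]$. It produces extra sums
$$\sum_{k=1}^{r-1}e\big((\alpha k^2+\alpha'k)/r+\ell k\big),\qquad\alpha,\alpha',\ell\in\mathbb Q.$$
Here $\alpha=\frac s4\big(f_v-\sum_{\rm legs}(B^{-1})_{11}\big)$, which is nonzero because the plumbing is nondegenerate.

Complete the square. Up to a constant and a factor $e(c'/r)$, the sum becomes $\sum_{k=1}^{r-1}g(k+a)$, where $g(t)=e(\alpha t^2/r+\ell t)$ and $a=\alpha'/(2\alpha)$. By telescoping, this differs from the quadratic sum $\sum_{k=0}^{r-1}g(k+a-\lfloor a\rfloor)$ by a fixed finite combination of terms $g(t_0)$ and $g(r+t_0)$ with $t_0\in\mathbb Q$. These terms lie in $\mathcal Q$.

This proves (10). Proposition 3 then gives (2).

### Asymptotics

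The transform of $u^{j/2}(\log u)^l$ is $r^{-1-j/2}$ times a polynomial in $\log r$ of degree exactly $l$. Watson's lemma therefore gives statement 1.

On a class $r\equiv r_0\pmod N$, the sum in (2) equals $\mathcal LK(r)$ for the single function $K=\sum_ce(cr_0)K_c\in\mathcal K$. If the convergent expansion of $K$ at $0$ is zero, then $K=0$ on $(0,\infty)$ by analyticity. In that case $\tau_{r,s}(M)=0$ at every level in the class. Otherwise the leading term of that expansion gives $\tau_{r,s}(M)\sim Cr^a(\log r)^l$ with $C\neq0$. This is statement 2. ∎

## 4. Proofs of Theorems B and D

**Proof of Theorem B.** Take $s=2$. We may take $N$ in Theorem A to be even.

First let $M$ be closed. At $r=3$ we have $A=e^{\pi i/3}$, so $A+A^{-1}=-A^2-A^{-2}=1$. Every link diagram therefore has Kauffman bracket $1$. Also, $\omega$ is the empty diagram plus the core of the annulus. Hence
$$\tau_{3,2}(M)=2^{b_1(M)}\ne0.$$
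So the class $r\equiv3\pmod N$ falls under the second alternative of Theorem A(2). On all classes the growth is at most polynomial.

The $SO(3)$ TQFT invariant satisfies
$$|RT_r(M)|=2^{-b_1(M)}\eta^{1+b_1(M)}|\tau_{r,2}(M)|,\qquad\eta=2\sin(2\pi/r)/\sqrt r .$$
By the theorem of Roberts and Benedetti–Petronio (see [DKM, §2]), $TV_r(M)=\|RT_r(M)\|^2$, up to a positive normalizing constant. This proves the closed case.

If $M$ has toroidal boundary, then $\|RT_r(M)\|^2=|RT_r(DM)|$, where $DM$ is the double. Since $\|DM\|\le2\|M\|=0$, the same argument applies to $DM$. ∎

**Proof of Theorem D.** The graph has two vertices of genus $1$ and Euler number $0$, joined by one edge. So (4) gives
$$\tau_{r,s}(M_0)=C_\Gamma|U_+|^6\sum_{j,k=1}^{r-1}\frac{[jk]}{[j][k]}.$$
By (6), $|U_+|^6$ is asymptotic to a positive multiple of $r^9$.

Expand $[jk]/[j]$ as a geometric sum. For $0<k<r$ one finds
$$\sum_{j=1}^{r-1}\frac{[jk]}{[j]}=\begin{cases}r-k&k\text{ odd},\\0&k\text{ even},\ s=1,\\-k&k\text{ even},\ s=2.\end{cases}$$
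When $s=2$, replace each even $k$ by $r-k$. In both cases the double sum becomes $s\sum_{k\text{ odd}}(r-k)/[k]$.

For $k\le r/4$ the summand is $r/k+O(1)$. This range contributes $\frac12r\log r+O(r)$ to the sum over odd $k$. The other summands are bounded, except when $s=2$ and $|k-r/2|<r/4$. There they equal $-\frac{r/2}{k-r/2}+O(1)$. Ordered by decreasing size, the numbers $1/(k-r/2)$ with $k$ odd alternate in sign, so this range contributes $O(r)$. Hence $\tau_{r,s}(M_0)\sim C_sr^{10}\log r$.

The conjecture would write $\tau_{r,1}(M_0)$ as a finite sum $\sum a_je(c_jr)r^{d_j}+O(1)$. Collecting the highest power gives $r^d(T(r)+o(1))$ for some $d$ and a nonzero trigonometric polynomial $T$. This forces $0<\limsup r^{-d}|\tau_{r,1}(M_0)|<\infty$, which is false for every $d$. ∎

## 5. Proof of Theorem C

**Step 1: a one-dimensional sum.** Since $p_jq_j$ is even, $p_j/q_j$ is represented by a leg with even framings. (Use the chain $(0,0)$ if $q_j=0$.) Its matrix has $(B^{-1})_{11}=q_j/p_j$, and its cokernel is cyclic of order $p_j$, generated by $\mathbf u_1$.

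For $s=2$ the summand of (7) is then $r$-periodic. Applying (5) with $n=r$ and $\mathsf C=B$ gives, for some rational $c'$,
$$\xi_j(k)=\pm2i\,e\Big(\frac{\operatorname{sig}B}8+\frac{c'}r\Big)\frac{(2\sqrt r)^l}{\sqrt{p_j}}\sum_{\nu\in(k/r+\mathbb Z)/p_j\mathbb Z}e^{-\pi irq_j\nu^2/p_j}\sin\frac{2\pi\nu}{p_j}.$$
By (6), $U_+=A^{-3}e(-(r+1)/8)\sqrt r/\sin(2\pi/r)$. Substituting into (4) gives
$$\tau_{r,2}(M)=\frac{\omega_r\,e(c''/r)}{\sqrt{rp_1p_2p_3}\,\sin(2\pi/r)}\,W,\qquad W=\sum R\,e^{\pi ir\Phi}.\tag{12}$$
Here $c''\in\mathbb Q$, and the sum runs over the points of $\mathcal C$ with $y=f/2+k/r$ and $0<k<r$.

For $f=0$ this substitution is immediate. For $f=1$ we have also replaced $(y,\nu_j)$ by $(y+\frac12,\nu_j+\frac{p_j}2)$, which leaves $R$ unchanged. We have $\zeta^{k^2}=e(-r/8)e^{\pi ir(k/r+1/2)^2}$. Since $q_j$ is even, the $j$-th exponential changes only by the factor $e(-rp_jq_j/8)$. These eighth roots of unity are absorbed in $\omega_r$.

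The poles of $R$ are simple. They are the points with $2y\in\mathbb Z$ at which no $\sin(2\pi\nu_j/p_j)$ vanishes. Write
$$R=R^{\rm sm}+\sum_{\text{poles}}\operatorname{Res}(R)\,\frac{\psi(y-y_0)}{y-y_0},$$
where $R^{\rm sm}$ is smooth on $\mathcal C$ and each polar term is supported near its own pole. Here $\psi$ is an even cutoff equal to $1$ near $0$. If its support is small enough, then $R^{\rm sm}(\chi)=R(\chi)$ for every $\chi$.

**Step 2: the smooth part.** Restoring the points with $k=0$ changes this part by $O(1)$. Use a partition of unity on $\mathcal C$ and Poisson summation on each arc. The $n$-th mode has phase $e\big(r(\Phi/2-ny+nf/2)\big)$.

This phase is stationary exactly where $\vartheta=n$, and $\Phi''/2=E\ne0$. Integration by parts shows that the modes without stationary points have total $O(1)$. By stationary phase, the smooth part of $W$ is
$$\sqrt{r/|E|}\;e(\operatorname{sgn}(E)/8)\sum_\chi R(\chi)e^{\pi ir\operatorname{cs}(\chi)}+O(1).\tag{13}$$

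**Step 3: one pole.** Put $t=r(y-y_0)$ and $g(t)=\psi(t/r)e(Et^2/2r)$. With $\Phi$ and $\vartheta$ evaluated at the pole, its contribution is
$$r\operatorname{Res}(R)\,e^{\pi ir\Phi}\sum_t\frac{e(t\vartheta)}t\,g(t).$$
There are two types of pole. In each case let $\sigma(\vartheta)=\sum_te(t\vartheta)/t$, summed symmetrically.

- **Type I:** $y_0=f/2$. Then $t\in\mathbb Z\setminus\{0\}$. The function $\sigma$ is odd and $1$-periodic, and $\sigma(\vartheta)=-2\pi i(\vartheta-\frac12)$ on $(0,1)$.
- **Type II:** $y_0=(1-f)/2$. Then $t\in\frac12+\mathbb Z$ and $\sigma(\vartheta)=\pi i\operatorname{sgn}\sin\pi\vartheta$.

Both series have uniformly bounded partial sums, so
$$\sum_t\frac{e(t\vartheta)}t\,g(t)=\int_{\mathbb R}\hat g(u)\,\sigma(\vartheta+u)\,du.$$
Here $\hat g$ is even and has integral $1$. For some $\eta_0>0$ we have $\sigma(\vartheta+u)+\sigma(\vartheta-u)=2\sigma(\vartheta)$ whenever $|u|<\eta_0$.

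Choose $\psi$ so that $|Ex|<\eta_0/2$ on its support. Integration by parts then gives $\int_{|u|\ge\eta_0}|\hat g|=O(r^{-\infty})$. So the pole contributes
$$r\operatorname{Res}(R)\,e^{\pi ir\Phi}\sigma(\vartheta)+O(r^{-\infty}).\tag{14}$$

**Step 4: multiplicities.** The poles fall into sets of eight points $(y_0,\pm\nu_1,\pm\nu_2,\pm\nu_3)$, one set for each $\rho\in X$. On such a set $\Phi=\operatorname{cs}(\rho)$, and
$$\operatorname{Res}(R)=\frac{(-1)^{2y_0}}{2\pi}\prod_j\sin(\pm2\pi\nu_j/p_j).$$

Write $\operatorname{tr}\rho(x_j)=2\cos2\pi a_j$ with $0<a_j<\frac12$. Put $u_0=a_1+a_2+a_3$ and $u_j=u_0-2a_j$. The function $\sigma$ is odd and satisfies $\sigma(\vartheta+1)=\pm\sigma(\vartheta)$. Hence the eight terms (14) add up to
$$\pm\frac r\pi\,e^{\pi ir\operatorname{cs}(\rho)}\prod_j\Big|\sin\frac{2\pi\nu_j}{p_j}\Big|\cdot\big(\sigma(u_0)-\sigma(u_1)-\sigma(u_2)-\sigma(u_3)\big)+O(r^{-\infty}),\tag{15}$$
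with a sign independent of $r$.

We have $0<u_0<\frac32$ and $-\frac12<u_j<1$. At most one of the four inequalities $u_0<1$, $u_1>0$, $u_2>0$, $u_3>0$ can fail. These are the classical spherical triangle inequalities. The character $\rho$ is irreducible and unitary if all four hold, reducible if one is an equality, and irreducible in $SL_2(\mathbb R)$ if one is strictly reversed.

Direct substitution gives the last factor of (15), divided by $-2\pi i$:

| | all four hold | $u_0=1$ | $u_0>1$ | some $u_j=0$ | some $u_j<0$ |
|---|---|---|---|---|---|
| Type I | $1$ | $1/2$ | $0$ | $1/2$ | $0$ |
| Type II | $1$ | $3/2$ | $2$ | $1/2$ | $0$ |

Type II means $\rho(h)=(-1)^{f+1}$. It remains to compare the sum of the traces with $-2$.

- If $u_0=1$, then $\sum\operatorname{tr}\rho(x_j)=-2-8\prod\cos\pi a_j<-2$. By monotonicity the sum is also less than $-2$ when $u_0>1$.
- If, say, $u_1\le0$, then $a_2+a_3<\frac12$. So $\operatorname{tr}\rho(x_2)+\operatorname{tr}\rho(x_3)>0$, and the sum exceeds $-2$.

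The table entry is therefore $m(\rho)$, and the main term of (15) equals
$$\frac{ir}4\,\epsilon_\rho\,m(\rho)\sqrt{p_1p_2p_3}\;\mathcal T(\rho)\,e^{\pi ir\operatorname{cs}(\rho)},\qquad\epsilon_\rho=\pm1.$$
Sum over $\rho$, add (13), and substitute into (12). The prefactor there equals $\omega_r\sqrt r\,(1+O(1/r))/(2\pi\sqrt{p_1p_2p_3})$, which gives Theorem C. ∎
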